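# Optimal multiplicity estimates for all differentially algebraic power series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the order of vanishing of a polynomial in arbitrary differentially algebraic power series. The bound is optimal up to a constant factor in every multidegree. In particular, Nesterenko's multiplicity estimate holds without its hypothesis, the D-property. We also prove an explicit version that covers implicit systems, irregular singularities and divergent solutions. It follows that two differential tree automata have the same generating function as soon as exponentially many coefficients agree, and that their equivalence is decidable in polynomial space.

## 1. Introduction

Let $k$ be a field of characteristic zero, and let $v$ denote the order at $x=0$. A series in $k[[x]]$ is *D-algebraic* if it satisfies a nontrivial polynomial differential equation.

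Ait El Manssour, Cheval, Shirmohammadi and Worrell [1] proved that the D-algebraic series are exactly the generating functions of differential tree automata. They deduced that equivalence of these automata is decidable, without a complexity bound. Behind this lies a question that is also central in transcendence theory: how many initial coefficients of a polynomial in D-algebraic series can vanish if it does not vanish identically?

### Previous results

Let $f_1,\dots,f_n$ be analytic at $0$ and solve a polynomial system $A_0(x,y)\,y_i'=A_i(x,y)$. Put $D=A_0\partial_x+\sum A_i\partial_{y_i}$. The solution has the *D-property* if there is a constant $c$ such that every nonzero $D$-stable prime ideal contains a polynomial $Q$ with $v(Q(x,f))\le c$. Assuming this, Nesterenko [17] proved that
$$v(P(x,f))\le C\,(\deg_xP+1)(\deg_yP+1)^n\qquad(P\ne0).\tag{N}$$
This is the zero estimate in his proof that $\pi$ and $e^\pi$ are algebraically independent.

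For algebraically independent functions, the D-property is automatic at a nonsingular point. There, Gabrielov [11] and Binyamini [3] gave explicit bounds. At a singular point it has had to be verified for each system or class of systems.

Later extensions of (N) keep a hypothesis on invariant ideals. Dolgalev [9] treats several points. Zorin [19] treats formal and algebraically dependent series under a weakened hypothesis. Binyamini [4] treats Newton polytopes, with bounds that involve the constant $c$. The recent global estimates of Binyamini and Salant [5] also assume a D-property.

Zero tests for general D-algebraic series go back to Denef and Lipshitz [8]; see also [6, 12]. The elementary complexity bounds in [7, 13] concern nonsingular systems. I know of no earlier elementary bound for the full class.

### New results

**Theorem A.** *Let $f_1,\dots,f_d\in k[[x]]$ be D-algebraic. There is a constant $C$ such that every $P\in k[y_1,\dots,y_d]$ with $P(f)\neq0$ satisfies*
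$$v(P(f))\le C\,\max_I\ \prod_{i\in I}(\deg_{y_i}P+1),$$
*where $I$ ranges over the index sets for which $(f_i)_{i\in I}$ is algebraically independent over $k$.*

Taking $x$ as one of the series gives (N) whenever $P(x,f)\ne0$, with no D-property, convergence or independence assumption.

The bound is optimal up to $C$. For independent $I$ and any degree bounds $n_i$, linear algebra gives a polynomial $P$ with $\deg_{y_i}P\le n_i$ and $\prod_{i\in I}(n_i+1)-1\le v(P(f))<\infty$.

The explicit version needs some notation. Put $O=k[[x]]$ and $\theta=x\,d/dx$. Extend $\theta$ to
$$O\{y\}=O[y_{ij}:1\le i\le d,\ j\ge0]$$
by $\theta y_{ij}=y_{i,j+1}$. For a fixed $f\in O^d$, let $H[f]$ be the result of substituting $\theta^jf_i$ for $y_{ij}$ in $H$.

Let $\mathcal D=O[\theta]$ be the ring of linear differential operators. A bar denotes the reduction map $\mathcal D\to\mathcal D/x\mathcal D=k[\theta]$. The *linearisation* of $H$ at $f$ is the row vector
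$$\ell(H)=\Big(\sum_j\frac{\partial H}{\partial y_{ij}}[f]\,\theta^j\Big)_{1\le i\le d}\in\mathcal D^d.$$
Fix $\rho\ge1$ and let $R=k[x,\,y_{ij}:j\le\rho]$. This is a polynomial ring in $m=d(\rho+1)+1$ variables.

**Definition.** Let $\kappa\ge1$ be an integer. A *presentation of $f$ with threshold $\kappa$* is a tuple $E_1,\dots,E_d\in R$ such that:

1. $E_b[f]=0$ for all $b$;
2. $\ell(E_b)=x^{q_b}L_b$ with $L_b\in\mathcal D^d$ and integers $0\le q_b\le\kappa$;
3. for the matrix $L$ with rows $L_b$, the polynomial $\chi=\det\bar L$ vanishes at no integer greater than $\kappa$.

Every tuple of D-algebraic series has a presentation (Section 7).

**Theorem B.** *Let $E$ be a presentation of $f$ with threshold $\kappa$, and let $P\in R$ satisfy $P[f]\ne0$. Suppose that $P,E_1,\dots,E_d$ have degree at most $e_u$ in the $u$-th variable of $R$, where $e_1,\dots,e_m$ are positive integers. Then*
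$$v(P[f])\le\kappa\,(2m)^{3m^2}\,e_1\cdots e_m.$$

The coefficients of the system enter only through $\kappa$. The solution $x^\kappa$ of $\theta y=\kappa y$ shows that this factor is needed.

A *differential tree automaton* is a weighted tree automaton whose weights at internal nodes are rational functions, evaluated at the size of the subtree. Section 8 recalls the details.

**Theorem C.**

1. *Consider two differential tree automata over $k$, with $d$ states in total and arities at most $\alpha\ge1$. Write their weights over a common denominator with no positive integer root. Suppose that this denominator and all numerators have degree at most $\rho\ge1$, and put $m=d(\rho+1)+1$. If the generating functions agree up to degree $(2m)^{3m^2}\alpha^m$, they are equal.*
2. *For differential tree automata over $\mathbb Q$, equality of ordinary generating functions, of labelled generating functions, and of tree series is decidable in PSPACE.*

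Exponential dependence on $d$ in part 1 is unavoidable. Take a leaf transition to state $d$ and transitions $\sigma(q+1,q+1)\to q$, all of weight $1$. State $1$ then has generating function $x^{2^{d-1}-1}$.

### Method

Following Nesterenko and Binyamini, we cut the hypersurface $P=0$ down to a point while keeping high contact with $f$. Their cuts come from differentiation, which fails on an invariant subvariety. That is where they need the D-property.

The new ingredient, Proposition 4, shows that a cut of controlled degree always exists. Otherwise, multiplier ideals produce an invariant variety that is smooth near $f$, and the order of contact of $f$ with it contradicts condition 3 above. We do not prove the D-property itself.

Obtaining equations of low degree from vanishing theorems goes back to [10]. Indicial polynomials are used to separate solutions in [8, 12].

## 2. Conventions and the geometric statement

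In Sections 2–6 we take $k=\mathbb C$ and fix $f,E,\kappa,P$ and $\mathbf e=(e_1,\dots,e_m)$ as in Theorem B. Put
$$K=\mathbb C((x)),\qquad J=d\rho,\qquad S=(2m^2)^m.$$
Note that $m\ge3$, $m\ge J+1$ and $m\ge d+2$.

Write $z=(y_{ij})_{j\le\rho}$, so that $R=\mathbb C[x,z]$, and put $F=(\theta^jf_i)_{j\le\rho}$. A *Puiseux point* is a vector $g\in\mathbb C[[x^{1/p}]]^{m-1}$ for some $p\ge1$. We write $H(g)$ for $H(x,g)$, so $H(F)=H[f]$. The order of a vector is the least order of its entries. For $H\in O[z]$,
$$v(H(g)-H(F))\ge v(g-F).\tag{1}$$

Since $H[f+\epsilon u]\equiv H[f]+\epsilon\,\ell(H)u$ modulo $\epsilon^2$, we have
$$\ell(\Lambda H)=\Lambda\,\ell(H)\qquad(\Lambda\in K[\theta],\ H\in K\{y\}).\tag{2}$$

A polynomial in $R$ has *size at most $h$* if its degree in the $u$-th variable is at most $he_u$ for every $u$. Size bounds add under multiplication and are preserved by partial differentiation. The variables, $P$ and the $E_b$ have size at most $1$.

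For an irreducible variety $V\subset\mathbb A^m$, let $\deg V$ be the degree of its closure in $(\mathbb P^1)^m$ with respect to the very ample bundle $\mathcal O(\mathbf e)$.

**Theorem D.** *Let $X\subset\mathbb A^m$ be irreducible of dimension $t+1$, and suppose that $H(F)=0$ for every $H$ vanishing on $X$. Then*
$$v(P(F))\le 8\kappa\,(2m)^{3mt}\deg X.$$

## 3. Smooth equations of small size

We use three standard facts about multiplier ideals [14]. Let $Y$ be a smooth projective variety of dimension $m$, let $\mathfrak a\ne0$ be an ideal sheaf, and let $\lambda>0$ be rational.

* **Definition.** Take a log resolution $\pi:Y'\to Y$ with $\mathfrak a\mathcal O_{Y'}=\mathcal O(-\sum a_iD_i)$ and $K_{Y'/Y}=\sum k_iD_i$. Then $\mathcal J(\mathfrak a^\lambda)$ is defined by the conditions $\operatorname{ord}_{D_i}\ge\lfloor\lambda a_i\rfloor-k_i$.
* **Skoda's theorem** [14, 9.6.21]. We have $\mathcal J(\mathfrak a^m)\subset\mathfrak a$.
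* **Global generation**, from Nadel vanishing and Mumford's theorem [14, 9.4.15 and 1.8.5]. Suppose that $\mathfrak a\otimes\mathcal O(A)$ is globally generated, $M-\lambda A$ is ample, and $B$ is very ample. Then $\mathcal J(\mathfrak a^\lambda)\otimes\mathcal O(K_Y+mB+M)$ is globally generated.

**Lemma 1.** *Let $\mathfrak p\subset R$ be prime, and let $0\ne\mathfrak a\subset\mathfrak p$ be generated by polynomials of size at most $h$, a positive integer. Then $\mathfrak aR_{\mathfrak p}$ is contained in a proper radical ideal of $R_{\mathfrak p}$ generated by polynomials of size at most $2mh$.*

*Proof.* View the generators as sections of $\mathcal O(h\mathbf e)$ on $Y=(\mathbb P^1)^m$, and write $\mathfrak a$ also for their base ideal. Let $\lambda$ be the minimum of $(k_i+1)/a_i$ over the indices with $a_i>0$ and $\mathfrak p\in\pi(D_i)$. Such indices exist because $\mathfrak a\subset\mathfrak p$.

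Among the divisors whose images contain $\mathfrak p$, the number $\lfloor\lambda a_i\rfloor-k_i$ equals $1$ for those attaining the minimum and is at most $0$ for the others. So the stalk $\mathcal J(\mathfrak a^\lambda)_{\mathfrak p}$ is the intersection of a nonempty family of primes containing $\mathfrak a$. For smaller exponents the stalk is the unit ideal, so Skoda's theorem gives $\lambda\le m$.

Apply global generation with $B$ of multidegree $\mathbf 1=(1,\dots,1)$ and $M$ of multidegree $mh\mathbf e+\mathbf 1$. Since $K_Y=-2B$, the stalk is generated by polynomials of multidegree at most $mh\mathbf e+(m-1)\mathbf 1\le2mh\mathbf e$. ∎

**Lemma 2.** *Let $\mathfrak p\subset R$ be a prime with $P\in\mathfrak p$ and $\mathfrak p\cap\mathbb C[x]=0$. There are an integer $h$ with $1\le h\le S/m$, a prime $\mathfrak q\subset\mathfrak p$, and $Q_1,\dots,Q_c\in\mathfrak q$ of size at most $h$, with $1\le c\le m$, such that:*

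* (a) *every element of $\mathfrak p$ of size at most $mh$ lies in $\mathfrak q$;*
* (b) *some $c\times c$ minor $\Delta$ of the Jacobian matrix $\partial Q/\partial z$ is not in $\mathfrak p$;*
* (c) *$(Q_1,\dots,Q_c)R_{\mathfrak p}=\mathfrak qR_{\mathfrak p}$.*

*Proof.* Let $I(h)\subset R_{\mathfrak p}$ be generated by the elements of $\mathfrak p$ of size at most $h$. Put $h_i=(2m^2)^i$. The heights of $I(h_0),\dots,I(h_m)$ are nondecreasing and lie in $\{1,\dots,m\}$. So for some $i<m$, the ideals $I(h_i)$ and $I(h_{i+1})$ have the same height $c$. Put $h=2mh_i$, so that $mh=h_{i+1}\le S$.

Lemma 1 gives a radical ideal $\mathfrak r$, generated in size at most $h$, with
$$I(h_i)\subset\mathfrak r\subset I(mh).$$
Choose a prime $\mathfrak q\subset\mathfrak p$ of height $c$ with $I(mh)\subset\mathfrak qR_{\mathfrak p}$. This gives (a).

The prime $\mathfrak qR_{\mathfrak p}$ is minimal over the radical ideal $\mathfrak r$, so $\mathfrak rR_{\mathfrak q}=\mathfrak qR_{\mathfrak q}$. By Nakayama's lemma, $c$ of the generators of $\mathfrak r$ generate $\mathfrak qR_{\mathfrak q}$. Call them $Q_1,\dots,Q_c$.

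The ring $R_{\mathfrak q}$ is a localisation of $\mathbb C(x)[z]$. By the Jacobian criterion in characteristic zero, some $c\times c$ minor $\Delta$ of $\partial Q/\partial z$ is not in $\mathfrak q$. Its size is at most $mh$, so (a) gives (b).

By (b), the local ring $R_{\mathfrak p}/(Q)$ is regular, hence a domain. So $(Q)R_{\mathfrak p}\subset\mathfrak qR_{\mathfrak p}$ are two primes with the same localisation at $\mathfrak q$. This gives (c). ∎

## 4. Approximate annihilators of bounded order

The point of the next lemma is that the order bound $J$ does not depend on the precision $\sigma$. It is a differential analogue of the degree bounds for syzygies over valuation rings in [2].

**Lemma 3.** *Let $\ell\in\mathcal D^d$ have order at most $\rho$. Let $w$ and $\sigma\ge1$ be integers with $\chi(w-i)\ne0$ for $0\le i<\sigma$. Then there are $\Lambda\in\mathcal D$ and $\Lambda'\in\mathcal D^d$, of order at most $J$, such that*
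$$\bar\Lambda(w)\ne0,\qquad\Lambda\ell+\Lambda'L\in x^\sigma\mathcal D^d.$$

*Proof.* Note that $x^\sigma\mathcal D=\mathcal Dx^\sigma$. Let $Z$ be the kernel of the left $\mathcal D$-linear map
$$\mathcal D\oplus\mathcal D^d\oplus\mathcal D^d\to\mathcal D^d,\qquad(\Lambda,\Lambda',\Lambda'')\mapsto\Lambda\ell+\Lambda'L+\Lambda''x^\sigma.$$

*A solution of unrestricted order.* Let $M=\mathcal D^d/\mathcal D^dL$. By the adjugate formula, $\chi(\theta)$ annihilates $M/xM$. Since $\chi(\theta-i)x^i=x^i\chi(\theta)$, the operator $\chi(\theta-i)$ maps $x^iM$ into $x^{i+1}M$. Hence $Z$ has an element with first coordinate $\prod_{0\le i<\sigma}\chi(\theta-i)$, and this polynomial does not vanish at $w$.

Let $Z_j$ consist of the elements of $Z$ of order at most $j$, and let $U_j\subset\mathbb C[\theta]^{2d+1}$ be its reduction modulo $x$. It now suffices to prove that
$$U_{j+1}=U_j+\theta U_j\qquad(j\ge J).\tag{3}$$
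Indeed, the reduction of the element just found is then a $\mathbb C[\theta]$-linear combination of elements of $U_J$. One of these has a first coordinate that does not vanish at $w$.

*Two dimension bounds.* The module $Z_j$ is the kernel of a map between free $O$-modules of ranks $(2d+1)(j+1)$ and $d(j+\rho+1)$. It is therefore a direct summand, and
$$s_j:=\dim_{\mathbb C}U_j=\operatorname{rank}_OZ_j\ge(d+1)(j+1)-d\rho.$$
In particular, $s_j>d(j+1)$ for $j\ge J$.

We also have $s_{j+1}-s_j\le d+1$. This difference is the dimension of the space of coefficients of $\theta^{j+1}$ in $K\otimes Z_{j+1}$. Elements whose leading coefficient vectors are independent over $K$ are left independent over the Ore domain $K[\theta]$. Over $K[\theta]$ the kernel is free of rank $d+1$, because one can solve for $\Lambda''$. The inequality follows.

*Proof of (3).* Let $j\ge J$. If $U_j$ had rank at most $d$ over $\mathbb C(\theta)$, it would project injectively to some $d$ coordinates, giving $s_j\le d(j+1)$. So its rank is at least $d+1$.

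Put $W_i=U_j+\theta U_j+\dots+\theta^iU_j$. Then $\dim W_i\ge(d+1)(i+1)$. Multiplication by $\theta$ maps $W_i/W_{i-1}$ onto $W_{i+1}/W_i$, so the dimensions of these quotients are nonincreasing. They are therefore all at least $d+1$. Thus
$$\dim W_1\ge s_j+d+1\ge s_{j+1}.$$
Since $W_1\subset U_{j+1}$, this proves (3). ∎

## 5. A cut always exists

**Proposition 4.** *Let $g$ be a Puiseux point with $P(g)=0$ and $r:=v(g-F)\ge2\kappa$. Then there is $G\in R$ of size at most $S$ such that*
$$G(g)\ne0,\qquad v(G(F))\ge\frac r{8m}.$$
*The case $G(F)=0$ is allowed.*

*Proof.* The number $r$ is finite because $P(F)\ne0$. Suppose that no such $G$ exists, and let $s\ge0$ be the largest integer less than $r/(8m)$.

Apply Lemma 2 to $\mathfrak p=\{H\in R:H(g)=0\}$. By (1), every $H\in\mathfrak p$ has $v(H(F))\ge r$. Our assumption and Lemma 2(a) give:
$$\text{if $H\notin\mathfrak q$ has size at most $mh$, then $v(H(F))\le s$.}\tag{4}$$
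In particular, $P,E_1,\dots,E_d\in\mathfrak q$ and $v(\Delta(F))\le s$. Put
$$w=\min_a v(Q_a(F))\ \ge r.$$

**Step 1. There is a Puiseux zero $g^*$ of $\mathfrak q$ with $v(g^*-F)\ge w-s$.**

Write $z=(z',z'')$, where $z'$ consists of the $c$ variables indexing the columns of $\Delta$. Let $g_1,g_2$ be Puiseux points with $g_1''=g_2''$ and $v(g_i-F)>s$. Taylor's formula gives $Q(g_1)-Q(g_2)=B\,(g_1'-g_2')$, where the matrix $B$ differs from $(\partial Q/\partial z')(F)$ by terms of order greater than $s$. Hence $v(\det B)\le s$, and
$$v(g_1-g_2)\ge v\big(Q(g_1)-Q(g_2)\big)-s.\tag{5}$$

Work in the complete domain $\mathcal A=\mathbb C[T][[x^{1/p}]]$, with $p$ chosen so that $\mathcal A$ contains the entries of $g$. The point
$$\gamma_0=\big(F',\ g''+T(F''-g'')\big)$$
is congruent to $F$ modulo $x^r$. So $Q(\gamma_0)\equiv0$ modulo $x^r$, and $\Delta(\gamma_0)$ is a unit times $x^\delta$ with $\delta\le s$. Since $r>2\delta$, Newton's lemma gives a zero $\gamma(T)\in\mathcal A^{m-1}$ of $Q$ with $\gamma''=\gamma_0''$ and $v(\gamma-F)\ge r-s>s$.

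By (5), $\gamma(0)=g$. Again by (5), the point $g^*=\gamma(1)$ satisfies $v(g^*-F)\ge w-s$.

The kernel of the evaluation $R\to\mathcal A$ at $\gamma(T)$ is a prime. It contains the $Q_a$, and it is contained in $\mathfrak p$ because $\gamma(0)=g$. By Lemma 2(c) it contains $\mathfrak q$. So $g^*$ is a zero of $\mathfrak q$.

Since $P(g^*)=0\ne P(F)$, we have $g^*\ne F$. Thus **$w$ is finite**, and it is an integer.

**Step 2. A derivation preserving $\mathfrak q$.**

Write
$$\theta Q_a=b_a+\sum_{i=1}^dM_{ai}\,y_{i,\rho+1},$$
where $M_{ai}\in R$ has size at most $h$ and $b_a\in R$ has size at most $2h$. Let $\mu$ be the rank of $M$ modulo $\mathfrak q$. After renumbering, the leading $\mu\times\mu$ minor $\Delta_1$ is not in $\mathfrak q$; if $\mu=0$, take $\Delta_1=1$. By (4), $v(\Delta_1(F))\le s$.

For $a>\mu$, form the determinant with rows $1,\dots,\mu,a$ whose columns are the first $\mu$ columns of $M$ and the column $\theta Q$. Expanding it in two ways gives
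$$\Delta_1\,\theta Q_a+\sum_{a'\le\mu}C_{aa'}\,\theta Q_{a'}=\beta_a+\sum_{i>\mu}N_{ai}\,y_{i,\rho+1}.\tag{6}$$
Here $C_{aa'}\in R$. Each $N_{ai}$ is a $(\mu+1)$-minor of $M$ and so lies in $\mathfrak q$. The minor $\beta_a$ of $(M\mid b)$ has size at most $(d+2)h\le mh$. Evaluating (6) at $f$ gives $v(\beta_a(F))\ge r$, because $\theta$ does not lower orders. By (4), $\beta_a\in\mathfrak q$.

Put $Y_i=\theta^{\rho+1}f_i\in O$ for $i>\mu$. Define $Y_1,\dots,Y_\mu\in\Delta_1^{-1}O[z]$ by the equations
$$b_a+\sum_iM_{ai}Y_i=0\qquad(a\le\mu).$$
Evaluate these equations at $F$ and compare with $(\theta Q_a)[f]$, which has order at least $w$. Cramer's rule gives
$$v\big(Y_i(F)-\theta^{\rho+1}f_i\big)\ge w-s\qquad(1\le i\le d).\tag{7}$$

Let $\xi$ be the derivation of $\mathcal B=O[z][1/\Delta_1]$ that extends $\theta$ on $O$ and satisfies
$$\xi y_{ij}=y_{i,j+1}\quad(j<\rho),\qquad \xi y_{i\rho}=Y_i.$$
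Then $\xi Q_a=0$ for $a\le\mu$. Substituting $Y_i$ for $y_{i,\rho+1}$ in (6) gives $\xi Q_a\in\mathfrak q\mathcal B$ for $a>\mu$.

Let $H\in\mathfrak q$. By Lemma 2(c), $UH\in(Q_1,\dots,Q_c)$ for some $U\in R\setminus\mathfrak p$. Applying $\xi$ gives $U\,\xi H\in\mathfrak q\mathcal B$. The ring $\mathcal B$ is flat over $R$, because $O$ is flat over $\mathbb C[x]$. So multiplication by $U$ is injective on $\mathcal B/\mathfrak q\mathcal B$, and $\xi H\in\mathfrak q\mathcal B$. Hence
$$\xi(\mathfrak q\mathcal B)\subset\mathfrak q\mathcal B.\tag{8}$$

**Step 3. A jet close to that of $f$.**

Since $v(g^*-F)>s$, the series $\Delta_1(g^*)$ and $\Delta_1(F)$ have the same finite order. Define a $K$-algebra homomorphism
$$\psi:K\{y\}\to\mathbb C((x^{1/p})),\qquad\psi(y_{ij})=(\xi^jy_{i0})(g^*).$$
The substitution $y_{ij}\mapsto\xi^jy_{i0}$ is the identity on $O[z]$ and carries $\theta$ to $\xi$. By (8) and Step 1,
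$$\psi(\theta^jH)=0\qquad(H\in\mathfrak q,\ j\ge0).\tag{9}$$

We claim that
$$v\big(\psi(y_{ij})-\theta^jf_i\big)\ge w-2ms\qquad(j\le\rho+J).\tag{10}$$
Put $\mathcal B_n=\Delta_1^{-n}O[z]$. Elements of $\mathcal B_n$ have order at least $-ns$ at $F$. Partial derivatives map $\mathcal B_n$ into $\mathcal B_{n+1}$, and $\xi$ maps it into $\mathcal B_{n+2}$.

For $H\in\mathcal B_n$, the chain rule gives
$$(\xi H)(F)-\theta(H(F))=\sum_i\frac{\partial H}{\partial y_{i\rho}}(F)\,\big(Y_i(F)-\theta^{\rho+1}f_i\big).$$
By (7), this has order at least $w-(n+2)s$. By Step 1 and (1), $\Delta_1(g^*)/\Delta_1(F)-1$ has order at least $w-2s>0$. Applying (1) to the numerator of $H$ as well, we find that $H(g^*)-H(F)$ also has order at least $w-(n+2)s$.

Now $H_j=\xi^jy_{i\rho}$ lies in $\mathcal B_{2j}$. The first estimate gives, by induction on $j$,
$$v\big(H_j(F)-\theta^{\rho+j}f_i\big)\ge w-2js.$$
The second gives $v(H_j(g^*)-H_j(F))\ge w-(2j+2)s$. Since $J+1\le m$, this proves (10) for indices from $\rho$ to $\rho+J$. For smaller indices it follows from Step 1.

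**Step 4. The contradiction.**

We have $2ms<w/4$ and $\kappa\le w/2$. Put $\sigma=2ms+1$. For $0\le i<\sigma$ we have $w-i>\kappa$, so $\chi(w-i)\ne0$.

Choose $a$ with $v(Q_a(F))=w$, and apply Lemma 3 to $\ell(Q_a)$. With the resulting operators, set
$$\Phi=\Lambda Q_a+\sum_{b=1}^d\Lambda'_b\big(x^{-q_b}E_b\big).$$
This differential polynomial involves only the $y_{ij}$ with $j\le\rho+J$, and its coefficients lie in $x^{-\kappa}O$. It is a $K$-linear combination of derivatives of elements of $\mathfrak q$, so $\psi(\Phi)=0$ by (9).

Expand $\psi(\Phi)$ by Taylor's formula at the point $(\theta^jf_i)$, using (10).

* The constant term is $\Phi[f]=\Lambda(Q_a(F))$. It has order exactly $w$, because $\bar\Lambda(w)\ne0$.
* By (2), $\ell(\Phi)=\Lambda\ell(Q_a)+\Lambda'L\in x^\sigma\mathcal D^d$. So the linear terms have order at least $\sigma+w-2ms=w+1$.
* The remaining terms have order at least $2(w-2ms)-\kappa>w$.

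Thus $\psi(\Phi)$ has order exactly $w$, contradicting $\psi(\Phi)=0$. ∎

## 6. Proof of Theorem D

We measure contact by Samuel multiplicities, as in [4]. Let $N=v(P(F))$. We may assume that $N\ge1$. Put $o=(0,F(0))\in\mathbb A^m$ and
$$\mathfrak b=\{H\in R:v(H(F))\ge N\}=(x^N,\ z-F_{<N}),$$
where $F_{<N}$ is the truncation of $F$ below degree $N$. For an irreducible variety $V$ through $o$, let $\varepsilon(V)$ be the Samuel multiplicity of $\mathfrak b$ in $\mathcal O_{V,o}$. Put $\varepsilon(V)=0$ if $o\notin V$.

**Cutting.** Let $V\ni o$ be irreducible of positive dimension. Let $G\in R$ have size at most $h$ and be nonzero on $V$, with divisor $\sum n_W[W]$ on $V$. Suppose that $G^a$ is integral over $\mathfrak b\mathcal O_{V,o}$ for an integer $a\ge1$. Then
$$\varepsilon(V)\le a\sum n_W\,\varepsilon(W),\qquad\sum n_W\deg W\le h\deg V.\tag{11}$$
The second inequality is Bézout's theorem. The first combines three facts from [16]:

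* Adjoining an integral element to an ideal does not change its multiplicity (Theorem 14.13). This applies to $\mathfrak b$ and $G^a$, in $\mathcal O_{V,o}$ and in its quotients.
* Passing to the quotient by a parameter that lies in the ideal does not decrease the multiplicity (Theorem 14.9).
* Multiplicity is additive over components of top dimension, weighted by length (Theorem 14.7). So the multiplicity of $\mathfrak b$ in $\mathcal O_{V,o}/(G^a)$ is $\sum a\,n_W\,\varepsilon(W)$.

**Lemma 5.** *Every irreducible $V\subset\{P=0\}$ satisfies $\varepsilon(V)\le4\kappa\,(16mS)^{\dim V}\deg V$.*

*Proof.* We use induction on $\dim V$, and may assume that $o\in V$.

If $V\subset\{x=0\}$, then $\mathfrak b$ generates the maximal ideal of $\mathcal O_{V,o}$. The multiplicity of a point on a projective variety is at most the degree, so
$$\varepsilon(V)\le\deg V.\tag{12}$$
This includes the case $\dim V=0$.

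Otherwise $V$ has Puiseux points $g$ with $g(0)=F(0)$. Let $r(V)$ be the supremum of $v(g-F)$ over these points. Applying (1) to $P$ gives $0<r(V)\le N$. We claim that, for $G\in R$ and an integer $a\ge1$,
$$v(G(F))\ge r(V)/a\ \Longrightarrow\ G^a\text{ is integral over }\mathfrak b\mathcal O_{V,o}.\tag{13}$$

By the valuative criterion [15], it suffices to check that $\varphi(G^a)$ lies in the ideal generated by $\varphi(\mathfrak b)$, for every local $\mathbb C$-algebra homomorphism $\varphi:\mathcal O_{V,o}\to\mathbb C[[\tau]]$.

If $\varphi(x)=0$, this holds because $G(o)=0$ and $\mathfrak b+(x)$ is the maximal ideal of $o$. If $\varphi(x)\ne0$, reparametrise so that $\varphi(x)=\tau^p$. Then $\varphi$ is evaluation at a Puiseux point $g$ of $V$. The ideal generated by $\varphi(\mathfrak b)$ has order $\min(N,v(g-F))=v(g-F)$, while (1) gives $v(G(g))\ge v(g-F)/a$. This proves (13).

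If $r(V)\le4\kappa$, apply (11) with $G=x$ and $a=4\kappa$. Together with (12), this gives $\varepsilon(V)\le4\kappa\deg V$.

If $r(V)>4\kappa$, choose a Puiseux point $g$ of $V$ with $v(g-F)\ge r(V)/2$. Proposition 4 gives a polynomial $G$ of size at most $S$, nonzero on $V$, with $v(G(F))\ge r(V)/(16m)$. Apply (11) with $a=16m$, and use the induction hypothesis for each $W$. ∎

**Lemma 6.** *We have $\varepsilon(X)\ge N/2^{t+1}$.*

*Proof.* Let $A$ be the completion of $\mathcal O_{X,o}$. Substituting $z=F$ gives a surjection $A\to O$ with kernel $I=(z-F)$, and $\mathfrak bA=I+(x^N)$. The ring $A$ is equidimensional and catenary of dimension $t+1$, so $\dim A_I=t$.

The finite $O$-module $A/I^j$ has rank equal to the length of $A_I/I^jA_I$. As $j\to\infty$, this length is at least $(1+o(1))\,j^t/t!$. Since $\mathfrak b^{2j}A\subset I^j+(x^{Nj})$,
$$\operatorname{length}(A/\mathfrak b^{2j}A)\ge(1+o(1))\,Nj^{t+1}/t!.$$
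The left side is asymptotic to $\varepsilon(X)(2j)^{t+1}/(t+1)!$. ∎

Finally, $P$ lies in $\mathfrak b$ and is nonzero on $X$. Apply (11) to $X$ with $G=P$ and $a=h=1$. Lemmas 5 and 6 give
$$N\le2^{t+1}\cdot4\kappa\,(16mS)^t\deg X=8\kappa\,(32mS)^t\deg X.$$
For $m\ge3$ we have $32m(2m^2)^m\le(2m)^{3m}$. This proves Theorem D. ∎

## 7. Proofs of Theorems A and B

**Reduction to $\mathbb C$.** The coefficients of $f$ and of its differential equations generate a countable field. Fix an embedding of this field in $\mathbb C$. It extends to the field obtained by adjoining the coefficients of any given $P$. Orders and algebraic independence are unchanged by extension of the constant field. So we may take $k=\mathbb C$, and the embedded $f$ does not depend on $P$.

**Proof of Theorem B.** Apply Theorem D with $X=\mathbb A^m$. Then $t=m-1$ and $\deg X=m!\,e_1\cdots e_m$, and we have $8\,m!\le(2m)^{3m}$. ∎

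**Proof of Theorem A.** For each $i$, choose a nonzero $E_i\in\mathbb C[x][y_{i0},y_{i1},\dots]$ with $E_i[f]=0$ and with minimal total degree in the $y_{ij}$. Some $\partial E_i/\partial y_{ij}$ is a nonzero polynomial, and by minimality it does not vanish at $f$.

So the rows $\ell(E_i)$ form a diagonal matrix with nonzero diagonal entries. Dividing each row by the largest possible power of $x$ gives a matrix $L$ with $\det\bar L\ne0$. Thus $E$ is a presentation of $f$, for some $\rho$ and $\kappa$ independent of $P$.

Let $X$ be the variety of the prime ideal $\{H\in R:H(F)=0\}$, and let $t+1$ be its dimension. Let $\delta\ge1$ bound the degrees of the $E_i$. Identify $y_i$ with $y_{i0}$. Take $e_u=\delta+\deg_{y_i}P$ when the $u$-th variable is $y_{i0}$, and $e_u=\delta$ for all other variables.

The hyperplane classes of the factors of $(\mathbb P^1)^m$ have square zero. Hence
$$\deg X=(t+1)!\sum_{|\Sigma|=t+1}d_\Sigma\prod_{u\in\Sigma}e_u.$$
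Here $d_\Sigma$ is the degree of the projection of $X$ to the coordinates in $\Sigma$. It is zero unless these coordinates are algebraically independent on $X$.

The numbers $d_\Sigma$ do not depend on $P$. If $d_\Sigma\ne0$, the series $f_i$ with $y_{i0}\in\Sigma$ are algebraically independent. Theorem D therefore gives the stated bound. ∎

## 8. Proof of Theorem C

A differential tree automaton [1] has finitely many states and finitely many weighted transitions $\sigma(q_1,\dots,q_a)\to q$. For $a=0$ the weight is a constant. For $a\ge1$ it is a rational function with no pole at a positive integer.

The size $|t|$ of a tree is its number of internal nodes. The weight of a run is the product of its transition weights, each evaluated at the size of the subtree rooted at the corresponding node. Let $\mu(t)_q$ be the total weight of the runs on $t$ with root state $q$, and put
$$\mathbf a_n=\sum_{|t|=n}\mu(t),\qquad f_q=\sum_n a_{n,q}\,x^n.$$
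For the final state $q$, the tree series is $t\mapsto\mu(t)_q$ and the ordinary generating function is $f_q$.

### Part 1

Take the disjoint union of the two automata. Write the weight of each non-leaf transition $\tau$ as $M_\tau/A$. Put
$$E_q=A(\theta)(y_{q0}-a_{0,q})-\sum_{\substack{\tau:\ \sigma(q_1,\dots,q_a)\to q\\ a\ge1}}M_\tau(\theta)\big(x\,y_{q_10}\cdots y_{q_a0}\big).$$
Decomposing a tree at its root shows that $E_q[f]=0$.

Each $E_q$ lies in $R$ and has degree at most $\alpha$ in every variable. The sum is divisible by $x$, so the linearisation reduces modulo $x$ to $A(\theta)$ times the identity matrix. Thus $\chi=A^d$, and $E$ is a presentation with threshold $1$.

By Theorem B, every linear combination of the $f_q$ that is not the zero series has order at most
$$N=(2m)^{3m^2}\alpha^m.$$
This proves part 1.

### Part 2

The input lists the transitions explicitly. Rational functions are given in lowest terms by dense lists of integer coefficients in binary.

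*Reduction to one problem.* Each of the three problems reduces in polynomial time to testing whether an integer linear combination of the $f_q$ is zero. For ordinary generating functions this is immediate. The labelled generating function is the ordinary one after every non-leaf weight is divided by $x$ [1].

For tree series, form the product of the disjoint union with itself, as in [1]. If $q,q'$ are the two final states, then
$$f_{(q,q)}-2f_{(q,q')}+f_{(q',q')}=\sum_t\big(\mu(t)_q-\mu(t)_{q'}\big)^2x^{|t|}.$$
This vanishes exactly when the two tree series agree.

*Reduction modulo primes.* Take $A$ to be the product of the denominators. By part 1, it suffices to test the coefficients $c_n$ of the linear combination for $n\le N$, and $\log N$ is polynomial in the input length.

Let $b$ be a common denominator of the leaf weights, and put $\Omega=(b\,A(1)\cdots A(N))^{\alpha N+1}$. A tree of size at most $N$ has at most $\alpha N+1$ nodes. So $\Omega$ and $\Omega c_n$ are integers with at most exponentially many bits. If $c_n\ne0$, some prime $p$ with polynomially many bits divides neither.

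We can enumerate all $n\le N$ and all primes $p\nmid\Omega$ of that length in polynomial space. It remains to compute $\mathbf a_n$ modulo $p$.

*Computing a coefficient.* We split trees in the middle, as in the depth reduction of [18]. A *context* is a tree with one leaf replaced by a hole. When the hole is filled with a tree $t$ of size $i$, the context acts on the row vector $\mu(t)$ by a matrix that depends only on the context and on $i$. Define:

* $C(i,j)$, the sum of these matrices over all contexts with $j-i$ internal nodes, so that $C(i,i)$ is the identity;
* $C_1(i,j)$, the same sum restricted to contexts whose hole is a child of the root;
* $\mathbf b_{i,n}$, the sum of $\mu(t)$ over the trees of size $i$ whose proper subtrees all have size at most $n/2$.

A tree of size $n\ge1$ has a unique minimal subtree of size greater than $n/2$. Likewise, for $i<j$, the subtree size crosses $(i+j)/2$ exactly once on the path from the hole to the root. Therefore
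$$\mathbf a_n=\sum_{n/2<i\le n}\mathbf b_{i,n}\,C(i,n),\qquad C(i,j)=\sum_{i\le i'\le\frac{i+j}2<j'\le j}C(i,i')\,C_1(i',j')\,C(j',j).$$

By enumerating the root transition and the sizes of its children, we compute $\mathbf b_{i,n}$ from the $\mathbf a_l$ with $l\le n/2$. Enumerating also the position of the hole, we compute $C_1(i',j')$ from the $\mathbf a_l$ with $l<j'-i'$.

Give $\mathbf a_n$ the parameter $n$, and give $C(i,j)$ the parameter $j-i$. Along any chain of recursive calls to $\mathbf a$ and $C$, the parameter at least halves every two calls. So the recursion has depth $O(\log N)$. Each call stores polynomially many counters and residues modulo $p$. The whole computation therefore uses polynomial space. ∎
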